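# The Gaussian core model at high density: self-consistent profiles and absence of freezing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study classical particles in $\mathbb R^d$ with a bounded repulsive pair potential whose Fourier transform is positive. The main example is Stillinger's Gaussian core model. A prediction going back to 1976 says that this system is fluid at every positive temperature once it is sufficiently compressed, and that above some temperature it does not freeze at any density. We prove both statements, in the form of uniqueness of the Gibbs measure, in every dimension and for a class of smooth potentials containing the Gaussian. At high density we also obtain exponential decay of correlations. The proof compares each conditional Gibbs law with the Poisson process whose intensity solves a convex, penalized entropy minimization problem.

## 1 Introduction

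The Gaussian core model consists of point particles that repel each other through the potential $e^{-|x|^2}$. It was introduced by Stillinger [18] and is a standard model of soft matter. Stillinger argued that its melting temperature tends to zero as the density grows, so that compression melts the solid. Density functional calculations and simulations support this *reentrant melting* and indicate a temperature above which no density produces a solid [12, 16]. Likos, Lang, Watzlawek and Löwen [13] proposed that the same picture holds for bounded repulsive potentials with positive Fourier transform.

The usual proofs that a system is fluid do not reach this regime. Cluster expansions and contraction arguments need the total interaction felt by one particle to be bounded by a suitable constant. Here that quantity is of order $\beta\rho$, where $\beta$ is the inverse temperature and $\rho$ the density, and it tends to infinity.

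**Our work and contribution.** We show that the Gibbs measure is unique and exponentially mixing as soon as the density exceeds a constant times a fixed power of $1+\beta$; see Theorem 4.6. Uniqueness follows at every temperature for large activity, and at every activity for high temperature; see Corollary 4.7. The Gibbs measure is then translation invariant, which excludes crystals. We do not prove that a solid exists elsewhere in the phase diagram, and our power of $\beta$ is far from the expected polylogarithmic threshold.

Our starting point is an argument of Ma, Tan, Xu and Yan [14] for soft-constrained Schrödinger bridges. They minimize relative entropy plus a penalty that is convex along mixtures. Freezing the derivative of the penalty gives an explicit Gibbs law, the minimizer is the self-consistent one, and the optimality gap equals a relative entropy plus a nonnegative remainder. The size of the penalty plays no role.

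We apply this argument to the interaction energy, conditionally on any part of the configuration. It produces a density profile that is stable under further conditioning and insensitive to distant particles. When the profile is nearly constant, the remaining fluctuations contribute a factor that asymptotically does not depend on it. These facts give mixing in one finite window, and a coupling extends it to infinite volume.

**Related literature.** Uniqueness at low activity is classical [17, 10]. Michelen and Perkins [15] extended it, for repulsive potentials, to activities $z<e/\int(1-e^{-\beta V})$ and somewhat beyond. At each temperature this is a bounded range. Kondratiev, Kuna and Ohlerich [11] obtained a spectral gap at all activities when $1-e^{-\beta V}$ is positive definite; see also [9]. For the Gaussian this hypothesis fails at every $\beta$. Indeed, along a line through the origin, $1-e^{-\beta V}$ extends to a nonconstant entire function that is bounded on the imaginary axis.

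Results on Kac potentials, such as [8, 5], concern $\beta\to0$ with $\beta\rho$ fixed. Sütő [19] proved asymptotic uniformity of high-density ground states, which does not exclude microscopic order. We know of no earlier uniqueness theorem for the Gaussian core model in $d\ge2$ at fixed temperature and unbounded activity, although we cannot rule out very recent overlapping work.

Several of our tools have earlier sources. Splitting the energy around a mean-field minimizer is standard for Coulomb gases [1]. The Gaussian integral in Lemma 3.6 and its decomposition into sectors come from the theory of Debye screening [3]. The exponential weights follow Combes and Thomas [4]. Section 4 combines finite-size criteria [6], disagreement percolation [2] and auxiliary bonds [7]; a related combination is used for Kac models in [5].

**Notations.** A configuration $\eta$ is a locally finite counting measure on $\mathbb R^d$, and $\eta_A$ is its restriction to $A$. Densities are identified with measures, and $\langle g,f\rangle=\int g\,df$. A *cell* is a cube $j+[0,1)^d$ with $j\in\mathbb Z^d$. Distances in $\mathbb Z^d$ use the sup norm. Constants $C,c>0$ depend only on $d$ and the potential.

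We write $\Pi_m$ for the Poisson law of intensity $m$. The relative entropy of $\Pi_{m'}$ with respect to $\Pi_m$ is
$$H(m'|m)=\int\Big(m'\log\frac{m'}m-m'+m\Big).$$
The integrand is at least $(\sqrt{m'}-\sqrt m)^2$, so Cauchy–Schwarz gives
$$\|m'-m\|_{L^1}^2\le2\big(\|m\|_{L^1}+\|m'\|_{L^1}\big)H(m'|m).\tag{1.1}$$

## 2 Preliminary

Let $V\ge0$ be an even integrable potential with $V(0)=1$, and fix $\beta,z>0$. Put
$$W=\beta V,\qquad Wf=W*f,\qquad\|f\|^2=\langle Wf,f\rangle,\qquad\lambda=ze^{\beta/2},\qquad v=\int V.$$
For a bounded Borel set $\Lambda$ and a Borel function $h:\Lambda\to[0,\infty]$, define the probability measure
$$\gamma_{\Lambda,h}(d\eta)=\frac{\lambda^{\eta(\Lambda)}}{\Xi(\Lambda,h)}\exp\Big(-\langle h,\eta\rangle-\tfrac12\|\eta\|^2\Big)\,d\eta,\tag{2.1}$$
where $d\eta=\sum_n\frac1{n!}dx_1\cdots dx_n$ on configurations in $\Lambda$. The factor $e^{\beta/2}$ cancels the self-interaction, so this is the usual grand canonical law at activity $z$.

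**Definition 2.1.** A law $P$ on configurations is a *Gibbs measure* if, for each bounded Borel $\Lambda$, the conditional law of $\eta_\Lambda$ given $\eta_{\Lambda^c}$ is $\gamma_{\Lambda,W\eta_{\Lambda^c}}$.

We formulate the predictions of [18, 12, 13] about the fluid phase as follows.

**Problem 1 (Absence of freezing).** Show that the Gibbs measure is unique

1. for each $\beta>0$ and all sufficiently large $z$;
2. for all sufficiently small $\beta$ and every $z>0$.

The following assumption is in force from now on.

**Assumption 2.2.** The potential $V$ is even and nonnegative, with $V(0)=1$. In addition:

- (i) $V$ is smooth, and for some $c>0$ we have $|\partial^\alpha V(x)|\le C_\alpha e^{-c|x|}$ for all $\alpha$.
- (ii) $\widehat V>0$, and $|\nabla\widehat V(k)|\le C(1+|k|)^N\widehat V(k)$ for some $N\ge1$.

In particular $V\le1$, and $\|\cdot\|$ is a Hilbert norm on finite signed measures.

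**Example 2.3 (Gaussian core).** For $V(x)=e^{-|x|^2}$ we have $\widehat V(k)=\pi^{d/2}e^{-|k|^2/4}$, so the assumption holds. It also holds for finite convex combinations of centered Gaussians, and for $\prod_r\operatorname{sech}x_r$.

We use two classical facts about these potentials [17, 10]. A Gibbs measure exists for all $\beta,z$, and it is unique if
$$z\int(1-e^{-W})<1/e.\tag{2.2}$$

Define the *mean-field density* $\rho=\rho(\beta,z)>0$ by
$$\rho e^{\beta v\rho}=\lambda.\tag{2.3}$$
A dilation of space multiplies $z$ and $\rho$ by a constant. We may therefore assume that $V\ge1/2$ on $[-1,1]^d$, and hence $v\ge1$.

**Lemma 2.4 (Particle numbers).** If $\Lambda$ is a finite union of cells, then for every $h\ge0$,
$$\mathbb E_{\gamma_{\Lambda,h}}[\eta(\Lambda)^2]\le C(1+\rho)^2|\Lambda|^2.$$

*Proof.* Condition on the configuration outside one cell, and let $p_n$ be the probability that the cell contains $n$ points. Adding a point costs energy at least $\beta n/2$, so
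$$p_{n+1}\le p_n\,\frac{\rho\,e^{\beta(v\rho-n/2)}}{n+1}\le\frac{p_n}2\qquad\text{for }n\ge2v\rho.$$
This proves the bound for one cell. Minkowski's inequality gives the general case. ∎

Consequently $W\eta$ is almost surely locally bounded under any Gibbs measure.

**Remark 2.5.** The intensity $\varrho$ of a translation invariant Gibbs measure satisfies $\rho-\frac12\le\varrho\le C(1+\rho)$. The upper bound follows from Lemma 2.4. The lower bound follows from (2.3) and $\varrho=z\,\mathbb Ee^{-W\eta(0)}\ge ze^{-\beta v\varrho}$. Thus $\rho$ is large exactly when the true density is large.

**Scales.** Set
$$\kappa=\frac1{4(d+1)},\qquad a=\frac{\kappa}{20d^2},\qquad\ell=\lceil\rho^a\rceil,\qquad\text{so that}\quad\ell^{8d^2}=O(\rho^{2\kappa/5}).\tag{2.4}$$
In all estimates preceding Theorem 4.6, and in the appendix, $\rho$ is large and $0<\beta\le\ell^{1/2}$. Asymptotic notation refers to $\rho\to\infty$ and is uniform in $\beta$ and all other data. A quantity is *negligible* if it is $O(\rho^{-n})$ for every $n$.

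The *blocks* are $B_i=\ell(i+[0,1)^d)$, indexed by *sites* $i\in\mathbb Z^d$. We put $Q_r(i)=\bigcup_{|j-i|\le r}B_j$ and $Q_r=Q_r(0)$. A *small domain* is a union of at most $17^d$ blocks. A *field* is a bounded nonnegative Borel function. We often use that if $\tau$ has at most $\rho^2$ points, then $W\tau$ is negligible at distance at least $\ell$ from them.

## 3 Mean-field problem and associated Poisson representation

### 3.1 Freezing the interaction

**Problem 2 (Penalized entropy minimization).** Given a bounded Borel set $\Lambda$ and a field $h$, find the minimum $\mathcal F(\Lambda,h)$ over densities $m\ge0$ on $\Lambda$ of
$$F(m)=\int_\Lambda\Big(m\log\frac m\lambda-m+hm\Big)+\tfrac12\|m\|^2.$$

If the last term is linearized at $m$, the minimizer becomes $\lambda e^{-h-Wm}$. The first part of the next result is the counterpart of the self-consistency principle of [14].

**Proposition 3.1 (Self-consistent profile).** There is a unique density $m=m[\Lambda,h]$, extended by zero outside $\Lambda$, such that
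$$m=\lambda e^{-h-Wm}\quad\text{on }\Lambda.\tag{3.1}$$
We call it the *profile*. It has the following properties.

1. For every bounded density $m'$ on $\Lambda$,
$$F(m')-F(m)=H(m'|m)+\tfrac12\|m'-m\|^2.\tag{3.2}$$
2. With $Z(m)=\int e^{-\|\eta-m\|^2/2}\,\Pi_m(d\eta)\le1$,
$$\gamma_{\Lambda,h}(d\eta)=\frac{e^{-\|\eta-m\|^2/2}}{Z(m)}\,\Pi_m(d\eta),\qquad\Xi(\Lambda,h)=e^{-\mathcal F(\Lambda,h)}Z(m).\tag{3.3}$$
3. Every cell $\Delta$ satisfies $m(\Delta)\le2v\rho$.
4. For every field $g$,
$$\mathcal F(\Lambda,h+g)-\mathcal F(\Lambda,h)=\int_0^1\langle g,m[\Lambda,h+tg]\rangle\,dt.\tag{3.4}$$

*Proof.* The right side of (3.1) defines a continuous compact map of $\{0\le m\le\lambda\}\subset L^2(\Lambda)$ into itself. Schauder's theorem gives a solution. Substituting (3.1) into $F$ yields (3.2), so every solution is the unique minimizer. It also yields $F(m)=-m(\Lambda)-\frac12\|m\|^2$.

By (3.1),
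$$\Pi_m(d\eta)=e^{-m(\Lambda)}\lambda^{\eta(\Lambda)}e^{-\langle h+Wm,\eta\rangle}d\eta.$$
Multiplying by $e^{-\|\eta-m\|^2/2}$ and expanding the square gives (3.3).

On a cell $\Delta$ we have $Wm\ge\beta m(\Delta)/2$, so $m(\Delta)\le\rho e^{\beta(v\rho-m(\Delta)/2)}$. This rules out $m(\Delta)>2v\rho$.

Finally, $t\mapsto\mathcal F(\Lambda,h+tg)$ is a minimum of affine functions with bounded slopes. It is therefore Lipschitz, and its derivative equals $\langle g,m[\Lambda,h+tg]\rangle$ wherever it exists. ∎

Adding (3.2) for two fields shows that the profile is $L^1$-continuous in $h$ for the sup norm. Hence the random profiles below are measurable.

**Lemma 3.2 (Cost of fluctuations).** Every profile on a small domain satisfies $Z(m)\ge\exp(-\frac12\rho^{1-3\kappa})$.

The proof, given in Appendix A, prescribes the particle numbers on a fine grid. The lemma implies that revealing part of the configuration barely changes the profile on the rest.

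**Proposition 3.3 (Stability under conditioning).** Let $\Lambda'\subset\Lambda$ be small domains and let $\eta\sim\gamma_{\Lambda,h}$. Put
$$m=m[\Lambda,h],\qquad m'=m[\Lambda',h+W\eta_{\Lambda\setminus\Lambda'}].$$
Then $\int_{\Lambda'}|m'-m|\le\rho^{1-\kappa}$ with probability $1-o(1)$.

*Proof.* Write $m_1=m\mathbf 1_{\Lambda'}$ and $\xi=(\eta-m)_{\Lambda\setminus\Lambda'}$. By (3.3), the law of $\eta_{\Lambda\setminus\Lambda'}$ has density $g/Z(m)$ with respect to $\Pi_{m-m_1}$, where
$$g=\int e^{-\|\sigma-m_1+\xi\|^2/2}\,\Pi_{m_1}(d\sigma).$$
Let $u=m'-m_1+\xi$. Equation (3.1) gives $\log(m'/m_1)=-Wu$ on $\Lambda'$, and therefore
$$\frac{d\Pi_{m_1}}{d\Pi_{m'}}(\sigma)=\exp\big(\langle Wu,\sigma-m'\rangle-H(m'|m_1)\big).$$
Since $\sigma-m_1+\xi=(\sigma-m')+u$, the linear terms cancel and
$$g=e^{-H(m'|m_1)-\|u\|^2/2}\,Z(m')\le e^{-H(m'|m_1)}.$$
Thus $\mathbb E\,e^{H(m'|m_1)}\le1/Z(m)$. By Lemma 3.2 and Markov's inequality, $H(m'|m_1)\le\rho^{1-3\kappa}$ with probability $1-o(1)$. On this event (1.1) gives
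$$\|m'-m_1\|_{L^1}^2\le C\ell^d\rho^{2-3\kappa}\le\rho^{2-2\kappa}.\qquad∎$$

### 3.2 Screening

Positive definiteness almost survives a small exponential weight. The following lemma is proved in Appendix A.

**Lemma 3.4.** Fix a coordinate $r$ and put $V_t(x)=V(x)\cosh(tx_r)$. For every $n$, the negative part of $\widehat V_t$ has integral $O(t^n)$ as $t\downarrow0$.

This lets us localize the convexity behind (3.2). Neither profile in the next statement needs to be close to a constant.

**Proposition 3.5 (Screening).** Let $m=m[\Lambda,h]$, $m'=m[\Lambda',h']$ and $Q=Q_1(j)$. Suppose that $\Lambda\cap Q=\Lambda'\cap Q$, and that $h-h'$ is uniformly negligible on this set. Then $\int_{B_j}|m-m'|$ is negligible.

*Proof.* It suffices to treat one cell $\Delta\subset B_j$, which we translate to $[0,1)^d$. Put $f=m-m'$, $t=\ell^{-1/2}$ and
$$\chi(x)=\Big(\sum_{r=1}^d\cosh(2tx_r)\Big)^{-1}\le2e^{-2t|x|_\infty}.$$
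By Proposition 3.1(3), $|Wf|\le C\beta\rho$, and the functions $f_{r,\pm}=e^{\pm tx_r}\chi f$ have $L^1$ norm at most $C\rho t^{-d}$.

Insert $f(y)=\frac12\sum_{r,\pm}e^{\pm2ty_r}\chi(y)f(y)$ in $Wf$ and symmetrize in $x,y$. This gives
$$\int\chi f\,Wf=\frac12\sum_{r,\pm}\iint f_{r,\pm}(x)\,W(x-y)\cosh\big(t(x_r-y_r)\big)\,f_{r,\pm}(y)\,dx\,dy.$$
By Fourier inversion and Lemma 3.4, the negative part of this expression is negligible. The contribution of $Q^c$ to the left side is also negligible, because $|x|_\infty\ge\ell$ there.

On $Q\setminus\Lambda$ we have $f=0$. On $Q\cap\Lambda$ we have $\log(m/m')=h'-h-Wf$. Hence
$$0\le\int_{Q\cap\Lambda}\chi f\log\frac m{m'}=\int_{Q\cap\Lambda}\chi f\,(h'-h)-\int_Q\chi f\,Wf,$$
and the right side has a negligible upper bound. The integrand on the left is nonnegative and $\chi\ge c$ on $\Delta$. So $H(m\mathbf 1_\Delta|m'\mathbf 1_\Delta)$ is negligible, and (1.1) completes the proof. ∎

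### 3.3 The fluctuation factor

Call a density $m$ *$t$-flat on $A$* if $\int_A|m-\rho|\le t\rho^{1-\kappa}$.

**Lemma 3.6 (Gaussian approximation).** If $m$ and $m'$ are densities on the same small domain and both are $10$-flat on it, then $Z(m)/Z(m')=1+o(1)$.

Both factors are asymptotic to the same Gaussian determinant. The proof is in Appendix A.

## 4 Uniqueness of the Gibbs measure

### 4.1 Mixing in a finite window

In this subsection $Q=Q_8$. A *boundary field* is a field that vanishes on $Q_7$. It may be arbitrarily large elsewhere.

**Definition 4.1.** Let $U\subset Q$ be a union of blocks and $\zeta$ a configuration in $U$. The pair $(U,\zeta)$ is *admissible* if $\zeta(U)\le\rho^2$ and $m[Q\setminus U,W\zeta]$ is $2$-flat on $Q_4\setminus U$. A configuration $\eta$ in $Q$ is *good* if $(U,\eta_U)$ is admissible for every such $U$.

**Lemma 4.2 (Good configurations are typical).** For every boundary field $b$, a sample of $\gamma_{Q,b}$ is good with probability $1-o(1)$.

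*Proof.* By Lemma 2.4, $\eta(Q)\le\rho^2$ with probability $1-o(1)$.

By (2.3), $\rho\mathbf 1_Q$ is the profile on $Q$ for the field $W(\rho\mathbf 1_{Q^c})$, which is negligible on $Q_7$. By screening, $m[Q,b]-\rho$ is negligible in $L^1(Q_6)$.

Fix $U$ and let $\Lambda'=Q_6\setminus U$. By Proposition 3.3, $m[\Lambda',W\eta_{Q\setminus\Lambda'}]$ is $\frac32$-flat on $\Lambda'$ with probability $1-o(1)$. Compare it with $m[Q\setminus U,W\eta_U]$. The domains agree on $Q_5$. The fields differ by the field of at most $\rho^2$ points outside $Q_6$, which is negligible on $Q_5$. By screening, the profiles differ negligibly in $L^1(Q_4)$, so $(U,\eta_U)$ is admissible.

There are at most $2^{17^d}$ choices of $U$, and a union bound finishes the proof. ∎

**Proposition 4.3 (Insensitivity to the boundary).** Let $(U,\zeta)$ be admissible, with $B_0\cap U=\emptyset$. For any boundary fields $b,b'$, the laws of $\eta_{B_0}$ under $\gamma_{Q\setminus U,W\zeta+b}$ and $\gamma_{Q\setminus U,W\zeta+b'}$ are at total variation distance $o(1)$.

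*Proof.* Put $\Lambda=Q_4\setminus U$. Call a field $h$ on $\Lambda$ *regular* if $m[\Lambda,h]$ is $4$-flat on $\Lambda$ and $h=W\zeta+W\tau$, where $\tau$ consists of at most $\rho^2$ points outside $Q_4$.

By admissibility and screening, $m[Q\setminus U,W\zeta+b]$ is $3$-flat on $\Lambda$. Condition on the particles outside $\Lambda$. By Proposition 3.3 and Lemma 2.4, with probability $1-o(1)$ the conditional law is $\gamma_{\Lambda,h}$ with $h$ regular. The same holds for $b'$. It therefore suffices to compare $\gamma_{\Lambda,h}$ and $\gamma_{\Lambda,h'}$ for regular $h,h'$. Note that $h-h'$ is negligible on $Q_3\cap\Lambda$.

Let $\Lambda^\circ=\Lambda\setminus B_0$. For a finite measure $\sigma\ge0$ on $B_0$, put
$$m_\sigma=m[\Lambda^\circ,h+W\sigma],\qquad m'_\sigma=m[\Lambda^\circ,h'+W\sigma].$$
By screening, $m_\sigma-m'_\sigma$ is negligible in $L^1(Q_2)$, uniformly in $\sigma$.

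Under $\gamma_{\Lambda,h}$, the density of $\eta_{B_0}$ is
$$p(\sigma)=\lambda^{\sigma(B_0)}e^{-\langle h,\sigma\rangle-\|\sigma\|^2/2}\,\frac{\Xi(\Lambda^\circ,h+W\sigma)}{\Xi(\Lambda,h)}.$$
Define $p'$ in the same way with $h'$. Equations (3.3) and (3.4) give
$$\frac{p(\sigma)}{p'(\sigma)}=c_*\exp\Big(\langle h'-h,\sigma\rangle-\int_0^1\langle W\sigma,m_{t\sigma}-m'_{t\sigma}\rangle\,dt\Big)\frac{Z(m_\sigma)}{Z(m'_\sigma)},\tag{4.1}$$
where $c_*$ does not depend on $\sigma$. If $\sigma(B_0)\le\rho^2$, the exponent is negligible. For the integral term, on $Q_2$ we use $W\sigma\le\beta\rho^2$ and the closeness of the profiles, while outside $Q_2$ the field $W\sigma$ is itself negligible.

Let $G$ be the set of configurations $\sigma$ with at most $\rho^2$ points for which $m_\sigma$ is $5$-flat on $\Lambda^\circ$. Define $G'$ likewise with $m'_\sigma$. By Proposition 3.3 and Lemma 2.4, $G$ has probability $1-o(1)$ under $p$, and $G'$ has probability $1-o(1)$ under $p'$.

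Take $\sigma\in G$. Up to negligible $L^1$ errors, $m'_\sigma$ equals $m_\sigma$ on $Q_2$, and by screening it equals $m[\Lambda,h']$ outside $Q_2$. So $m'_\sigma$ is $10$-flat on $\Lambda^\circ$. The symmetric statement holds on $G'$.

Lemma 3.6 and (4.1) now give $p/p'=c_*(1+o(1))$ uniformly on $G\cup G'$. This set has probability $1-o(1)$ under both laws. Hence $c_*=1+o(1)$, and the claim follows. ∎

### 4.2 Decoupling distant blocks

The potential has infinite range, so a layer of blocks does not separate its two sides. We restore separation with auxiliary variables.

Let $\eta$ be sampled from a Gibbs measure, and write $\eta_i=\eta_{B_i}$ and $n_i=\eta(B_i)$. An *edge* is a pair $e=\{i,j\}$ of sites with $|e|:=|i-j|\ge2$. Put
$$I_e=\langle W\eta_i,\eta_j\rangle,\qquad J_e=\sup_{x\in B_i,\,y\in B_j}W(x-y)\le C\beta e^{-c\ell|e|}.$$
Then $0\le I_e\le J_e(n_i^2+n_j^2)$. Given $\eta$, declare the edges *closed* independently with probabilities
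$$\exp\big(I_e-J_e(n_i^2+n_j^2)\big),\tag{4.2}$$
and *open* otherwise. By Lemma 2.4, the product of (4.2) over all edges at a given site is almost surely positive.

Let $\Lambda$ be a finite union of blocks. Condition on $\eta_{\Lambda^c}$ and on the states of a set $E$ of edges, and suppose that all edges of $E$ touching $\Lambda$ are closed. Bayes' formula gives the following rule.

**(D)** The conditional law of $\eta_\Lambda$ is obtained from $\gamma_{\Lambda,W\eta_{\Lambda^c}}$ by deleting $I_e$ from the energy for each $e\in E$ touching $\Lambda$, and adding $J_en_i^2$ for each endpoint $i$ of $e$ with $B_i\subset\Lambda$.

**Lemma 4.4 (Closed windows).** Let $Q=Q_8$, and let $U\subset Q$ be a union of blocks. Condition on $\eta_{U\cup Q^c}$ and on a set of edges containing all those that touch $Q$. Suppose that the latter are closed and that $\eta(U)\le\rho^2$. Then the conditional law of $\eta_{Q\setminus U}$ is at negligible total variation distance from $\gamma_{Q\setminus U,W\eta_U+b}$ for some boundary field $b$.

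*Proof.* By (D), a block outside $Q$ interacts only with the adjacent blocks of $Q$. These interactions define $b$. Up to normalization, the remaining changes multiply $\gamma_{Q\setminus U,W\eta_U+b}$ by a factor $\Theta$ with
$$e^{-\delta\,\eta(Q)^2}\le\Theta\le1,\qquad\delta=\sum_{e\ni0}J_e.$$
The total variation distance is at most $1-\mathbb E\Theta\le\delta\,\mathbb E[\eta(Q)^2]$, with expectations under the unmodified law. This is negligible by Lemma 2.4. ∎

All these statements apply equally to the translated windows $Q_8(i)$.

### 4.3 Passage to infinite volume

**Proposition 4.5 (Coupling).** Let $P,P'$ be Gibbs measures and let $\Gamma\subset\mathbb Z^d$ be finite. There is a coupling of $\eta\sim P$ and $\eta'\sim P'$ such that $\eta'$ is independent of $(\eta_j)_{j\notin\Gamma}$ and
$$\mathbb P(\eta_i\ne\eta'_i)\le e^{9-\operatorname{dist}(i,\Gamma^c)}\qquad\text{for all }i.$$

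*Proof.* **Step 1: construction.** Equip both copies with edge variables. We reveal the same variables in both copies, in an order determined by what has been seen. In each copy, new variables are drawn from their conditional law given the variables already revealed in that copy. As in [2], this preserves both marginal laws, however the two draws are coupled. Draws are independent unless stated otherwise.

First reveal the configurations at all sites outside $\Gamma$, and then all edges with an endpoint outside $\Gamma$. We maintain a set $K$ of *marked* sites. It consists of $\Gamma^c$, the endpoints of revealed edges that are open in at least one copy, and the sites that have failed the test below. Repeat the following, breaking ties in a fixed order.

1. If some site of $\Gamma$ within distance $17$ of $K$ has not been inspected, *inspect* it by revealing all its edges.
2. Otherwise, if some site $i$ at distance exactly $9$ from $K$ has not been tested, *test* it by revealing $\eta_i,\eta'_i$ with a maximal coupling. The site *fails* if $\eta_i\ne\eta'_i$.

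The procedure stops after at most $2|\Gamma|$ steps. Let $R$ be the set of sites at distance at least $10$ from the final $K$. No site of $R$ has been tested. Every edge between $R$ and $R^c$ has been revealed, and every revealed edge touching $R$ is closed in both copies. The sites outside $R$ that are adjacent to $R$ have all passed the test.

By (D), the two conditional laws of the configuration on $R$ coincide. We draw the same configuration on $R$ in both copies, and then draw all remaining variables. Given the two initial exterior configurations, $\eta'$ has its own conditional Gibbs law, which gives the stated independence. It remains to bound $\mathbb P(i\notin R)$.

**Step 2: separated obstacles are unlikely.** An *object* is a single site or an edge. A site is *active* if it failed the test. An edge is *active* if it is open in at least one copy. We claim that, for some $\varepsilon=o(1)$, every finite family $\mathcal O$ of objects at mutual distances at least $18$ satisfies
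$$\mathbb P(\text{all objects of }\mathcal O\text{ are active})\le\prod_{o\in\mathcal O}2\varepsilon^{1/4}e^{-4\operatorname{diam}o}.\tag{4.3}$$

When a site $j$ is tested, $Q_8(j)$ contains no marked site. All edges touching it have been revealed and are closed. The revealed particles in it agree in the two copies, and they form a pair $(U,\zeta)$ as in Definition 4.1. There are four possible causes of activity.

*(a) A site fails although its pair is admissible.* Each of the two conditional laws at the site is a mixture of marginals of the laws in Lemma 4.4. By Proposition 4.3, the conditional probability of failure is at most $\varepsilon$. For a fixed set $S$ of sites, the product of $\varepsilon^{-1}\mathbf 1\{\text{(a) occurs at }j\}$ over the sites $j\in S$ tested so far is a supermartingale. So (a) occurs throughout $S$ with probability at most $\varepsilon^{|S|}$.

*(b) A site $j$ fails and its pair is not admissible.* Then in the first copy all edges touching $Q_8(j)$ are closed, and $\eta$ is not good in $Q_8(j)$. For a separated set $S$, condition the first copy on the closure of all edges touching the corresponding windows, which are disjoint. By Lemmas 4.4 and 4.2, each window is good with probability at least $1-\varepsilon$, given all particles outside it. So (b) occurs throughout $S$ with probability at most $\varepsilon^{|S|}$.

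*(c), (d) An edge is open in the first, respectively second, copy.* Given the particles, $e=\{j,k\}$ is open with probability at most $J_e(n_j^2+n_k^2)$. By successive conditioning and Lemma 2.4, a family of disjoint edges is open in a given copy with probability at most
$$\prod_eCJ_e\rho^2\ell^{2d}\le\prod_e\varepsilon e^{-16|e|}.$$

Assign one of its two possible causes to each object. The resulting event is an intersection of four events, so its probability is at most the geometric mean of the four bounds. Summing over assignments proves (4.3).

**Step 3: counting chains.** Put $L=\operatorname{dist}(i,\Gamma^c)$. We may assume $L>9$. Each newly marked site belongs to an active object within distance $17$ of the earlier marked set. So if $i\notin R$, there are active objects $o_1,\dots,o_n$ with
$$\operatorname{dist}(i,o_1)\le9,\qquad\operatorname{dist}(o_k,o_{k+1})\le17,\qquad\operatorname{dist}(o_n,\Gamma^c)\le17.$$
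In particular $\sum_k(\operatorname{diam}o_k+17)\ge L-9$.

Choose such a chain with $n$ minimal. Nonconsecutive objects are then at distance at least $18$. Apply (4.3) to the odd and even indices separately, and take the geometric mean. A given chain of this kind is active with probability at most $\prod_k\sqrt2\,\varepsilon^{1/8}e^{-2\operatorname{diam}o_k}$.

At most $C(1+r)^d$ objects of diameter $r$ lie within distance $17$ of a given object. Therefore, for large $\rho$,
$$\mathbb P(i\notin R)\le e^{9-L}\sum_{n\ge1}\Big(C\varepsilon^{1/8}\sum_{r\ge0}(1+r)^de^{17-r}\Big)^n\le e^{9-L}.\qquad∎$$

We can now state and prove the main result.

**Theorem 4.6 (Uniqueness at high density).** Let $d\ge1$ and let $V$ satisfy Assumption 2.2. There is a constant $C=C(d,V)$ such that the following hold whenever
$$\rho(\beta,z)\ge C(1+\beta)^{160d^2(d+1)}.\tag{4.4}$$

1. There is exactly one Gibbs measure $P$. It is invariant under translations and under every orthogonal map preserving $V$.
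2. Let $f,g$ be bounded measurable functions of $\eta_A$ and $\eta_{A'}$ respectively, with $A$ bounded. Then, with $a$ as in (2.4),
$$|\operatorname{Cov}_P(f,g)|\le C(1+\operatorname{diam}A)^d\,\|f\|_\infty\|g\|_\infty\exp\Big(-\frac{\operatorname{dist}(A,A')}{C\rho^a}\Big).$$

*Proof.* Since $2/a=160d^2(d+1)$, condition (4.4) ensures that $\rho$ is large and $\beta\le\ell^{1/2}$. So Proposition 4.5 applies.

(1) Letting $\Gamma\uparrow\mathbb Z^d$ shows that any two Gibbs measures agree on every finite union of blocks. The stated symmetries map Gibbs measures to Gibbs measures, so they preserve $P$.

(2) Let $D,D'$ be the sets of sites whose blocks meet $A,A'$, and let $L=\operatorname{dist}(D,D')$. Apply Proposition 4.5 with $P'=P$ and $\Gamma=\{j:\operatorname{dist}(j,D)<L\}$. Then $f(\eta')$ is independent of $g(\eta)$, so
$$|\operatorname{Cov}_P(f,g)|=\big|\mathbb E[(f(\eta)-f(\eta'))g(\eta)]\big|\le2\|f\|_\infty\|g\|_\infty|D|e^{9-L}.$$
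Finally, $|D|\le(2+\operatorname{diam}A)^d$ and $\operatorname{dist}(A,A')\le\sqrt d\,\ell(L+1)$. ∎

**Corollary 4.7 (Solution of Problem 1).** Under Assumption 2.2, and in particular for the Gaussian core model in any dimension:

1. for each $\beta>0$, the Gibbs measure is unique for all sufficiently large $z$;
2. there is $\beta_0>0$ such that it is unique for all $\beta\le\beta_0$ and all $z>0$.

*Proof.* For fixed $\beta$ we have $\rho(\beta,z)\to\infty$ as $z\to\infty$, which gives (1).

For $\beta\le1$, Theorem 4.6 applies whenever $\rho\ge\rho_1$, where $\rho_1$ does not depend on $\beta$. If $\rho<\rho_1$, then (2.3) gives
$$z\int(1-e^{-W})\le\beta v\rho_1e^{v\rho_1}.$$
So (2.2) holds once $\beta$ is small, which proves (2). ∎

## References

1. S. Armstrong and S. Serfaty. Local laws and rigidity for Coulomb gases at any temperature. *Ann. Probab.* 49, 2021.
2. J. van den Berg and C. Maes. Disagreement percolation in the study of Markov fields. *Ann. Probab.* 22, 1994.
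3. D. Brydges and P. Federbush. Debye screening. *Comm. Math. Phys.* 73, 1980.
4. J.-M. Combes and L. Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators. *Comm. Math. Phys.* 34, 1973.
5. A. De Masi, I. Merola, E. Presutti and Y. Vignaud. Potts models in the continuum. Uniqueness and exponential decay in the restricted ensembles. *J. Stat. Phys.* 133, 2008.
6. R. Dobrushin and S. Shlosman. Constructive criterion for the uniqueness of Gibbs field. In *Statistical Physics and Dynamical Systems*, Birkhäuser, 1985.
7. R. Edwards and A. Sokal. Generalization of the Fortuin–Kasteleyn–Swendsen–Wang representation and Monte Carlo algorithm. *Phys. Rev. D* 38, 1988.
8. D. Gates and O. Penrose. The van der Waals limit for classical systems. I. *Comm. Math. Phys.* 15, 1969.
9. A. Göbel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins and L. Schiller. Uniqueness, analyticity and mixing for Gibbs point processes via spectral gaps. Preprint, 2026 (cited from memory; not used in the proofs).
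10. S. Jansen. Cluster expansions for Gibbs point processes. *Adv. Appl. Probab.* 51, 2019.
11. Y. Kondratiev, T. Kuna and N. Ohlerich. Spectral gap for Glauber type dynamics for a special class of potentials. *Electron. J. Probab.* 18, 2013.
12. A. Lang, C. N. Likos, M. Watzlawek and H. Löwen. Fluid and solid phases of the Gaussian core model. *J. Phys.: Condens. Matter* 12, 2000.
13. C. N. Likos, A. Lang, M. Watzlawek and H. Löwen. Criterion for determining clustering versus reentrant melting behavior for bounded interaction potentials. *Phys. Rev. E* 63, 2001.
14. J. Ma, Y. Tan, R. Xu and Q. Yan. Soft-constrained Schrödinger bridge for generative AI: numerical algorithms and approximation guarantees. arXiv preprint, November 2026.
15. M. Michelen and W. Perkins. Potential-weighted connective constants and uniqueness of Gibbs measures. arXiv preprint, 2021.
16. S. Prestipino, F. Saija and P. V. Giaquinta. Phase diagram of the Gaussian-core model. *Phys. Rev. E* 71, 2005.
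17. D. Ruelle. Superstable interactions in classical statistical mechanics. *Comm. Math. Phys.* 18, 1970.
18. F. H. Stillinger. Phase transitions in the Gaussian core system. *J. Chem. Phys.* 65, 1976.
19. A. Sütő. Ground state at high density. *Comm. Math. Phys.* 305, 2011.

## Appendix A: Additional Proofs

**Proof of Lemma 3.2.** Divide $\Lambda$ into $n=|\Lambda|p^d$ cubes of side $1/p$, where $p=\lceil\rho^{1/(2d+2)}\rceil$. Let $E$ be the event that each such cube $q$ contains exactly $\lfloor m(q)\rfloor$ points. A Poisson variable of mean $\mu$ equals $\lfloor\mu\rfloor$ with probability at least $c(1+\mu)^{-1/2}$. Since $m(q)\le2v\rho$, we get $\Pi_m(E)\ge\rho^{-n}$.

Given $E$, the points are independent, and those in $q$ have law $m\mathbf 1_q/m(q)$. The conditional mean of $\eta-m$ has total variation norm at most $n$, so its squared norm $\|\cdot\|^2$ is at most $\beta n^2$. If $X,X'$ are independent points with the same law in one cube, the variance of $\delta_X$ in this norm is
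$$\tfrac12\mathbb E\|\delta_X-\delta_{X'}\|^2=\beta\,\mathbb E[1-V(X-X')]\le C\beta p^{-2}.$$
There are at most $2v\rho|\Lambda|$ points. Restricting to $E$ and applying Jensen's inequality gives
$$-\log Z(m)\le n\log\rho+\tfrac12\beta n^2+C\beta\rho|\Lambda|p^{-2}\le C\ell^{2d+1}\rho^{1-4\kappa}.$$
By (2.4), this is at most $\frac12\rho^{1-3\kappa}$ for large $\rho$. ∎

**Proof of Lemma 3.4.** For small $t$, the functions $V_t$ form a bounded set in Schwartz space. So the region $|k|>t^{-1/(2N)}$ contributes $O(t^n)$ for every $n$.

Fix $|k|\le t^{-1/(2N)}$ and put $u(s)=\widehat V(k+se_r)$. Expanding the hyperbolic cosine gives, uniformly in $k$,
$$\widehat V_t(k)=\sum_{j<n}\frac{(-1)^jt^{2j}}{(2j)!}u^{(2j)}(0)+O(t^{2n}).$$
By Assumption 2.2(ii), $0<u(s)\le Cu(0)$ for $|s|\le\sqrt t$. All derivatives of $\widehat V$ are bounded. So the Taylor polynomial of $u$ of degree $2n-1$ is bounded on this interval by $C_n(u(0)+t^n)$.

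Equivalence of norms on polynomials of that degree yields $t^j|u^{(2j)}(0)|\le C_n(u(0)+t^n)$. Hence, for small $t$,
$$\widehat V_t(k)\ge u(0)-C_nt\,(u(0)+t^n)-C_nt^{2n}\ge-C_n't^n.$$
The region considered has volume $O(t^{-d/(2N)})$ and $n$ is arbitrary, so the lemma follows. ∎

**Proof of Lemma 3.6.** Let $\Lambda$ be the domain, which we may assume nonempty. Let $\varphi$ be a centered stationary Gaussian process on $\mathbb R^d$ with covariance $W$. It has smooth paths. Since $e^{-\|f\|^2/2}=\mathbb Ee^{i\langle\varphi,f\rangle}$,
$$Z(m)=\mathbb E\exp\int_\Lambda(e^{i\varphi}-1-i\varphi)\,m.\tag{A.1}$$
We show that $Z(m)=(1+o(1))Z_*$, where $Z_*=\mathbb E\exp(-\frac\rho2\int_\Lambda\varphi^2)$ does not depend on $m$. Fix $k=\lceil1/a\rceil$, so that $\ell^k\ge\rho$.

*Step 1: the Gaussian integral.* Let $w_1\ge w_2\ge\cdots$ be the eigenvalues of $W$ on $L^2(\Lambda)$. Then $w_1\le\beta v$. The functions that are polynomials of degree less than $k$ on each cube of the grid of mesh $1/\ell$ form a space of dimension $r\le C\ell^{2d}$. By Taylor's theorem, the expected squared $L^2$ distance from $\varphi$ to this space is at most $C\beta\ell^{d-2k}\le1/\rho$. Therefore $\sum_{j>r}w_j\le1/\rho$, and
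$$-2\log Z_*=\sum_j\log(1+\rho w_j)\le r\log(1+\rho\beta v)+1\le\ell^{3d}.\tag{A.2}$$
Diagonalization also gives, for real $f\in L^2(\Lambda)$,
$$\mathbb E\exp\Big(-\frac\rho2\int_\Lambda(\varphi-f)^2\Big)\le Z_*\exp\Big(-\frac{\int_\Lambda f^2}{2(1+\beta v)}\Big).\tag{A.3}$$

*Step 2: localization.* Put
$$T=\ell^{4d},\qquad M=\ell^{2d+1},\qquad s=\ell^{-2d-2},\qquad A=s^{-d}T=O(\rho^{2\kappa/5}).$$
Let $\mathcal S$ be the event that all derivatives of $\varphi$ of orders $1$ and $k$ are bounded by $M$ on $\Lambda$. Fernique's theorem, applied on each cell, gives $\mathbb P(\mathcal S^c)\le C\ell^de^{-cM^2/\beta}\le e^{-T}$. Let
$$\mathcal E=\mathcal S\cap\Big\{\int_\Lambda(1-\cos\varphi)\,m\le T\Big\}.$$
The complement of $\mathcal E$ contributes at most $2e^{-T}$ in modulus to (A.1). By (A.2), this is $o(Z_*)$.

Divide $\Lambda$ into cubes of side $s$. By flatness, each has $m$-mass at least $\rho s^d/2$, which is much larger than $T$. On $\mathcal S$, the oscillation of $\varphi$ on each cube is $O(1/\ell)$. So on $\mathcal E$ the function $\varphi$ stays at distance less than $1$ from $2\pi\mathbb Z$ throughout $\Lambda$.

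Blocks are connected, so on $\mathcal E$ we can write $\varphi=2\pi\nu+\psi$, where $\nu$ is an integer constant on each block and $|\psi|<1$. This partitions $\mathcal E$ into events $\mathcal E_\nu$.

*Step 3: expansion on $\mathcal E_\nu$.* Let $S=\sup_\Lambda|\psi|$. Taylor's theorem and equivalence of norms for polynomials, applied on the cubes of side $s$, give
$$S^2\le Cs^{-d}\int_\Lambda\psi^2+C(Ms^k)^2,\qquad Ms^k\le\ell^{-k}\le\rho^{-1}.\tag{A.4}$$
Since $1-\cos\psi\ge\psi^2/3$, flatness gives $\rho\int_\Lambda\psi^2\le3T+10\rho^{1-\kappa}S^2$. Insert this in (A.4). As $s^{-d}\rho^{-\kappa}=o(1)$, we obtain $S^2\le CA/\rho$. Consequently
$$\int_\Lambda(e^{i\varphi}-1-i\varphi)\,m=-2\pi i\int_\Lambda\nu m-\frac\rho2\int_\Lambda\psi^2+O\big(\rho^{1-\kappa}S^2+\rho\ell^dS^3\big).$$
The error is $O(A\rho^{-\kappa}+\ell^dA^{3/2}\rho^{-1/2})=o(1)$, uniformly in $\nu$.

*Step 4: summation.* By (A.3) and $\beta\le\ell^{1/2}$, the events with $\nu\ne0$ contribute in modulus at most
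$$2Z_*\sum_{\nu\ne0}\exp\Big(-c\ell^{d-1/2}\sum_{B_i\subset\Lambda}\nu_i^2\Big)=o(Z_*).$$

For $\nu=0$, it remains to show that $\mathcal E_0^c$ contributes $o(Z_*)$ to the expectation defining $Z_*$. On $\mathcal S\cap\{\rho\int_\Lambda\varphi^2\le T\}$, inequality (A.4) applied to $\varphi$ gives $\sup_\Lambda\varphi^2\le CA/\rho<1$. Flatness then gives $\int_\Lambda(1-\cos\varphi)\,m\le T/2+o(1)$, so this event is contained in $\mathcal E_0$.

The contribution of $\mathcal E_0^c$ is therefore at most $e^{-T}+e^{-T/2}$, which is $o(Z_*)$ by (A.2). Hence $Z(m)=(1+o(1))Z_*$, and the same holds for $m'$. ∎
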